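\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Ot}{\widetilde O}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\sssp}{\textsc{Sssp}}
\newcommand{\Alg}{\textsc{Region-Stepping}}

\title{Parallel Shortest Paths with Real Weights\\ Using Region Stepping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dijkstra's algorithm finds single-source shortest paths (\sssp) for arbitrary nonnegative real weights with nearly linear work, but its depth is linear. On sparse graphs, the known ways of lowering the depth by a polynomial factor either raise the work by a polynomial factor or have a cost that grows with the magnitude of the weights.

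We present \Alg, which avoids both. It is a randomized algorithm that solves \sssp{} exactly on an undirected graph with $n$ vertices, $m$ edges and nonnegative real weights in $m^{1+o(1)}$ work and $O(n^{0.998})$ depth. It only adds, subtracts and compares weights. The same bounds hold for a topologically sorted acyclic digraph with real weights of either sign. The algorithm covers the graph by small regions of low overlap, so that every shortest path either can be routed through one of a few pivots or crosses regions whose total size is a small fraction of the graph. The construction also yields an exact hopset of almost-linear size and hopbound $m^{1-\Omega(1)}$ in almost-linear work.
\end{abstract}

\section{Introduction}

In the single-source shortest path problem (\sssp) we are given a graph with $n$ vertices, $m$ edges and nonnegative real weights, and we want the distance from a source to every vertex. Dijkstra's algorithm does this in $\Ot(m)$ work, and parallel priority queues bring its depth to $\Ot(n)$~\cite{PK}. A long-standing question, and the starting point of the Radius-Stepping algorithm of Blelloch, Gu, Sun and Tangwongsan~\cite{BGST}, is whether the depth can be lowered substantially while the work stays close to Dijkstra's.

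Radius-Stepping settles about $\rho$ vertices at a time. It reaches depth $\Ot(\frac n\rho\log L)$, where $L$ is the ratio of the largest to the smallest positive weight, after a preprocessing phase with $\Ot(m+n\rho^2)$ work. Two costs separate this from the goal: the factor $\rho^2$ and the dependence on $L$.

Either cost can be removed alone. For integer weights at most $L$, scaling gives $\Ot(m\log L)$ work and $n^{1/2+o(1)}\log L$ depth~\cite{CF,RHMGZ}. For real weights, Shi and Spencer~\cite{SS} obtain $\Ot(m+n\rho^2)$ work and $\Ot(n/\rho)$ depth in undirected graphs, and Hair, Li, Li and Zhang~\cite{HLLZ} recently matched this in digraphs up to subpolynomial factors. On a sparse graph with real weights, these bounds give no polynomial saving in depth without a polynomial loss in work.

\medskip\noindent\textbf{Our Contributions:} We remove both costs at once, in the undirected setting of~\cite{BGST,SS}.

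\begin{theorem}\label{thm:main}
On a connected undirected graph with nonnegative real weights, \sssp{} can be solved exactly, with high probability, in $m^{1+o(1)}$ work and $\min\{m^{1-1/140+o(1)},\,O(n^{0.998})\}$ depth. Weights are only added, subtracted and compared.
\end{theorem}

To our knowledge this is the first almost work-efficient algorithm with polynomially sublinear depth for sparse real-weighted graphs. It has two consequences. The first covers every dynamic program that is a shortest path computation in an explicitly given acyclic graph.

\begin{corollary}\label{cor:dag}
The bounds of Theorem~\ref{thm:main} hold for acyclic digraphs with arbitrary real weights, given a topological order.
\end{corollary}

\begin{corollary}\label{cor:hopset}
In $m^{1+o(1)}$ work one can, with high probability, add $m^{1+o(1)}$ weighted shortcut edges to an undirected real-weighted graph so that no distance changes and every distance is attained by a path with $m^{1-1/140+o(1)}$ edges.
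\end{corollary}

The algorithm is recursive and gains a factor $g^{\Omega(1)}$ in depth per level, where $g=n^{o(1)}$. A level may spend $g^{O(1)}$ work per vertex on its own computations, since these costs only add. However, it may pass each vertex to only polylogarithmically many recursive calls, since these factors multiply. Meeting this second constraint is the main difficulty.

Each level stores exact distances from $g^{O(1)}$ \emph{pivots}, and a few partitions of the graph into \emph{regions}. Routes through a pivot are evaluated directly. Every other relevant path crosses regions of total size only about a $1/g$ fraction of the graph. Section~\ref{sec:algo} shows how to use this. The pivots give upper and lower bounds on all distances, and the gap between the bounds tells us at which scale the weights may be rounded. An integer algorithm then finds an order in which to solve the regions exactly.

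Section~\ref{sec:prep} builds the regions. We first cut the graph into cells, which gives no gain. A path can be confined to small parts of a cell unless many vertices of the cell are reachable from it by a cheap detour. If this happens in many cells, we record a nearby path as a \emph{track}. Any other path that runs along a track is almost tight for a potential derived from the track, so a few potentials per vertex serve all paths.

We have not optimized the exponents, and the algorithm is not practical. General digraphs remain open.

\section{Preliminaries}

We use the work-depth model on a randomized PRAM in which reals can be added, subtracted and compared. Rational multiples with $O(\log n)$-bit coefficients occur only in comparisons, and are handled by clearing denominators and doubling. Random numbers in an interval are drawn from a grid with $n^{O(1)}$ points.

Replace each vertex by a path of zero-weight edges, so that all degrees are at most $3$. Until Section~\ref{sec:together}, $n$ denotes the new number of vertices, which is $O(m)$. Next, replace each weight $w$ by the pair $(w,1)$, ordered lexicographically. All weights are now positive, and the first coordinate of a distance is the original distance. Our arguments hold in any ordered vector space over the rationals, so we continue to speak of numbers.

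Fix
\[
g=2^{\lceil\sqrt{\log n}\,\rceil},\qquad K=g^{114},\qquad \varepsilon=1/140 .
\]
The notation $\Ot$ hides powers of $\log n$ with absolute exponents. Such factors are $g^{o(1)}$, and we assume $n$ is large. During the recursion, $G=(V,E,w)$ is the current connected graph, $N=|V|$, and $d$ is the distance in $G$. The parameters $n$ and $g$ stay fixed.

A \emph{potential} is a function $\varphi$ with $|\varphi(u)-\varphi(v)|\le d(u,v)$. For a walk $W$ from $u$ to $v$ of length $w(W)$, put
\[
\ex_\varphi(W)=\varphi(u)+w(W)-\varphi(v),\qquad \delta_\varphi(u,v)=\varphi(u)+d(u,v)-\varphi(v).
\]
The \emph{excess} $\ex_\varphi$ is nonnegative and additive along a walk. We use it as a length on directed edges, and $\delta_\varphi$ is the resulting distance. We write $\ex_a,\delta_a$ when $\varphi=d(a,\cdot)$.

\begin{lemma}[\cite{CF,RHMGZ}]\label{lem:int}
In a digraph with $N'$ vertices, $m'$ edges and nonnegative integer weights at most $n^{O(1)}$, exact \sssp{} takes $\Ot(m'+N')$ work and $\Ot((N')^{1/2+o(1)})$ depth, with high probability.
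\end{lemma}

Taking a majority of $O(\log n)$ runs makes the failure probability polynomially small in $n$. To \emph{round at scale $\rho$} is to round each length down to a multiple of $\rho/N^4$ and cap it at $100\rho$. Rounded distances are computed by Lemma~\ref{lem:int}. They never exceed true distances, and those below $100\rho$ are off by at most $\rho/N^3$.

In a \emph{race at scale $\rho$}, lengths are rounded at scale $\rho$, and each of a set of centers draws an independent geometric head start with mean $\rho/(c_0\log n)$, for a large constant $c_0$. The \emph{value} of a center at $v$ is its rounded distance to $v$ minus its head start. A center of least value \emph{wins} $v$, and its \emph{lead} is the gap to the best other center. One call to Lemma~\ref{lem:int} finds all winners, if the name of the center is carried in low-order digits. The following is the standard consequence of memorylessness.

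\begin{lemma}[\cite{MPX}]\label{lem:race}
With high probability all head starts are at most $\rho/8$. At any fixed vertex reachable from a center, the lead exceeds $\rho/\log^2n$ with probability $1-O(1/\log n)$.
\end{lemma}

\begin{definition}[Clean walk]
Given a set $S$ of pivots, a walk $W$ from $u$ to $v$ is \emph{clean} if $w(W)<d(u,p)+d(p,v)$ for all $p\in S$.
\end{definition}

Subwalks and reversals of clean walks are clean, by the triangle inequality and symmetry.

\begin{definition}[Cover]
A \emph{cover} of a walk by a family of vertex sets splits its vertex sequence into consecutive \emph{segments}, each assigned a set that contains it. The \emph{size} of the cover is the sum, over the segments, of the sizes of their sets.
\end{definition}

\begin{definition}[Region system]\label{def:system}
A \emph{region system} for $G$ consists of a set $S$ of $g^{O(1)}$ pivots, their distances to all vertices, and $J=\Ot(1)$ partitions $\Pi_1,\dots,\Pi_J$ of $V$ into connected \emph{regions} of at most $N/K$ vertices each. Every clean walk must have a cover by regions with $\Ot(g^{129})$ segments and size $\Ot(N/g)$.

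The graph $G$ is \emph{prepared} if $N\le g^{200}$, or if it has a region system and $G[R]$ is prepared for every region $R$.
\end{definition}

\section{The Region-Stepping Algorithm}\label{sec:algo}

The input is a prepared graph $G$, a set $A\subseteq V$, and labels $y$ on $A$, which the algorithm lowers. Let $y_0$ be the initial labels. We assume that one of them is finite, since otherwise there is nothing to do. Put
\[
D(v)=\min_{u\in A}\,\bigl(y_0(u)+d(u,v)\bigr).
\]

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1:} $\Alg(G,A,y)$
\begin{enumerate}[itemsep=2pt,topsep=3pt]
\item If $N\le g^{200}$, run Dijkstra's algorithm in $G[A]$ from the labels $y$ and return.
\item Compute $D(p)$ for all $p\in S$. For $v\in A$ compute
\[
\varphi^+(v)=\min_{p\in S}\bigl(D(p)+d(p,v)\bigr),\qquad \varphi^-(v)=\max_{p\in S}\bigl(D(p)-d(p,v)\bigr)
\]
and the \emph{gap} $\gamma(v)=\varphi^+(v)-\varphi^-(v)$. Set $y(v)\leftarrow\min\{y(v),\varphi^+(v)\}$.
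\item Let $\theta_1$ be the least positive gap and $\theta_{i+1}$ the least gap above $2\theta_i$. The vertices with gap in $[\theta_i,2\theta_i]$ form \emph{level} $i$.
\item Repeat for $\Theta(\log n)$ \emph{rounds}. Relax every edge of $G[A]$. Then, in parallel for each dyadic interval $[i,j]$ of level indices and each $\varphi\in\{\varphi^+,\varphi^-\}$, call $\textsc{Propagate}(X,\varphi,\theta_i)$, where $X$ is the union of levels $i,\dots,j+1$. Each vertex keeps its least label.
\end{enumerate}
\end{minipage}}
\end{center}

The functions $D$, $\varphi^+$ and $\varphi^-$ are potentials on $V$. They satisfy $\varphi^-\le D\le\varphi^+$, with equality at the pivots. The procedure \textsc{Propagate} is given in Section~\ref{sec:steps}.

\begin{theorem}[Correctness]\label{thm:correct}
On return, $y(v)\ge D(v)$ for all $v\in A$, and $y(v)\le y_0(u)+w(W)$ for every walk $W$ from $u$ to $v$ in $G[A]$. In particular, $y=D$ if $A=V$.
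\end{theorem}

\begin{theorem}[Work and depth]\label{thm:cost}
Algorithm~1 takes $|A|\,n^{o(1)}$ work and $g^{O(1)}N^{1-\varepsilon}$ depth.
\end{theorem}

We prove both by induction on $N$, so below they may be assumed for the regions of $G$.

\subsection{Number of Steps}\label{sec:steps}

In a call $\textsc{Propagate}(X,\varphi,\theta)$, all gaps in $X$ are at least $\theta$. Let $f^*(v)$ be the minimum of
\[
\max\{y(u)-\varphi(u),\,-2\theta\}+\ex_\varphi(W)
\]
over walks $W$ in $G[X]$ from any $u$ to $v$. Shift the starting values by $2\theta$ and round at scale $\theta$. This gives $f$ with $-2\theta\le f\le f^*$, and $f^*\le f+\theta/N^3$ wherever $f\le2\theta$. Let $H$ be the digraph on $\{v\in X:f(v)\le2\theta\}$ whose edges are the $e=(u,v)$ with
\[
f(u)+\ex_\varphi(e)\le f(v)+\theta/N^3 .
\]
If $f^*(v)\le2\theta$, then every walk that attains $f^*(v)$ lies in $H$.

\begin{lemma}\label{lem:H}
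The vertex sequence of a walk in $H$ with at most $N^3$ edges splits into at most six clean walks.
\end{lemma}

\begin{proof}
Summing the edge inequalities bounds the excess by $5\theta$. Splitting greedily gives at most six walks of excess less than $\theta$. Let $W$ be one of them, from $u$ to $v$, and let $p\in S$. If $\varphi=\varphi^-$, then $\delta_\varphi(p,v)=D(p)+d(p,v)-\varphi^-(v)\ge\gamma(v)\ge\theta$. If $\varphi=\varphi^+$, then likewise $\delta_\varphi(u,p)\ge\gamma(u)\ge\theta$. In both cases $\ex_\varphi(W)<\delta_\varphi(u,p)+\delta_\varphi(p,v)$, which says that $w(W)<d(u,p)+d(p,v)$.
\end{proof}

The procedure finishes the vertices of $H$ in \emph{steps} $t=1,\dots,T$. Let $s_0=N/g^{130}$ and $s_t=2^is_0$, where $2^i$ is the largest power of two dividing $t$. In step $t$, a region is \emph{allowed} if it has at most $s_t$ vertices.

Scan a walk as follows. Remove its longest prefix that lies in one allowed region of $\Pi_1$, then the longest prefix of the rest that lies in one allowed region of $\Pi_2$, and so on up to $\Pi_J$. Prefixes may be empty. The walk is \emph{hard} if something remains. A hard walk is not contained in any allowed region, and its extensions are hard.

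The \emph{slab} of step $t$ consists of the unfinished vertices that are not the end of a hard walk of $H$ on unfinished vertices. The state of a scan is a vertex together with an index $j\le J+1$. Hence one reachability computation finds the slab, and each other unfinished vertex ends such a hard walk with at most $(J+1)N$ edges.

To process the slab, do the following for $j=1,\dots,J$. Relax all edges of $H$. Then, in parallel for each allowed $R\in\Pi_j$ that meets the slab, run Algorithm~1 on $G[R]$ and the slab vertices in $R$. After these $J$ passes, the slab is finished.

\begin{lemma}\label{lem:steps}
For a suitable $T=\Ot(g^{129})$, every vertex of $H$ is finished after $T$ steps. The final label of $v$ is at most $y(u)+w(W)$ for every walk $W$ from $u$ to $v$ in $H$, where $y(u)$ is the label at the start of the call.
\end{lemma}

\begin{proof}
Consider a walk ending in the current slab. Its maximal unfinished suffix lies in the slab and is not hard. The vertex before the suffix, if any, has the required label by induction on $t$. The $J$ passes carry the label through the $J$ pieces of the scan. This proves the second claim for finished vertices.

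Suppose some vertex is unfinished after step $T$. It ends a hard walk $W_T$ for step $T$. The first vertex of $W_T$ was unfinished after step $T-1$, so it ends a hard walk $W_{T-1}$ for that step, and so on. The concatenation $W_1\cdots W_T$ has at most $N^3$ edges. By Lemma~\ref{lem:H} it has a cover with $\Ot(g^{129})$ segments and size $\Ot(N/g)$.

Each $W_t$ either contains an edge between two segments or lies within one segment. Take a segment with region $R$, and let $i\ge0$ be least with $2^is_0\ge|R|$. The segment contains no $W_t$ with $2^i\mid t$, so it contains fewer than $2^i$ of these walks. Summing over the segments,
\[
T\le\sum 2^i\le\sum\bigl(1+2|R|/s_0\bigr)=\Ot(g^{129}).
\]
A larger $T$ is therefore a contradiction.
\end{proof}

\begin{lemma}\label{lem:prop}
Let $W$ be a walk from $u$ to $v$ in $G[X]$, and let $\alpha\ge y(u)$. Suppose $\alpha-\varphi(u)\ge-2\theta$ and $\alpha+w(W)-\varphi(v)\le2\theta$. Then \textsc{Propagate} ends with $y(v)\le\alpha+w(W)$.
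\end{lemma}

\begin{proof}
We have $f^*(v)\le\alpha+w(W)-\varphi(v)\le2\theta$, so a walk attaining $f^*(v)$ lies in $H$. Lemma~\ref{lem:steps} gives $y(v)\le\varphi(v)+f^*(v)$.
\end{proof}

\subsection{Number of Rounds}

\begin{proof}[Proof of Theorem~\ref{thm:correct}]
Every update preserves $y\ge D$, because $D$ is a potential and $\varphi^+\ge D$.

Fix $W$ from $u$ to $v$ with $y_0(u)$ finite. For $z$ on $W$, let $y_W(z)$ be $y_0(u)$ plus the length of $W$ up to $z$. If $y_W(v)\ge\varphi^+(v)$, line~2 suffices. Otherwise, along $W$, the quantity $\varphi^+-y_W$ is positive and nonincreasing, and $y_W-\varphi^-$ is nonnegative and nondecreasing. Their sum is $\gamma$. Let $z^*$ minimize $\gamma$ on $W$, with value $\gamma^*>0$ and level $i^*$.

On the part of $W$ up to $z^*$ we have $0\le y_W-\varphi^-\le\gamma^*$. So if $z$ precedes $z'$ in this part, then $\gamma(z')\le\gamma(z)+\gamma^*\le2\gamma(z)$, and the level of $z'$ exceeds that of $z$ by at most one. Let $\mu(z)$ be the least level seen on $W$ up to $z$. Then $\mu$ is nonincreasing, it ends at $i^*$, and the level of $z$ is $\mu(z)$ or $\mu(z)+1$.

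Split the range from $i^*$ to $\mu(u)$ into $O(\log n)$ dyadic intervals. For such an interval $[i,j]$, the vertices with $\mu\in[i,j]$ form a subwalk inside levels $i,\dots,j+1$. On it, $|y_W-\varphi^-|\le\gamma^*\le2\theta_i$. By Lemma~\ref{lem:prop}, one round carries the bound $y\le y_W$ across this subwalk, and the next relaxation carries it over the following edge.

After $z^*$ we have $0<\varphi^+-y_W\le\gamma^*$. The same argument applies with $\varphi^+$, taking $\mu(z)$ to be the least level from $z$ to the end of $W$. Thus $O(\log n)$ rounds suffice.
\end{proof}

\subsection{Work and Depth}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Levels are found by sorting and pointer jumping. Apart from recursive calls, the algorithm takes $g^{O(1)}|A|$ work and $g^{O(1)}N^{0.6}$ depth. A vertex takes part in $\Ot(1)$ calls to \textsc{Propagate}. In each it belongs to at most one slab, and so to at most $J$ recursive calls. The recursion has at most $\log n/\log K\le\sqrt{\log n}$ levels. The work is therefore $g^{O(1)}(\log n)^{O(\sqrt{\log n})}|A|=|A|\,n^{o(1)}$.

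We show that the depth is at most $\Gamma N^{1-\varepsilon}$, where $\Gamma$ is a sufficiently large fixed power of $g$. This holds in the base case. Otherwise, since $\sum_{t\le T}s_t/s_0\le T(1+\log T)$, the recursive calls contribute
\[
\Ot(1)\sum_{t\le T}\Gamma s_t^{1-\varepsilon}\le\Ot(g^{129})\,\Gamma s_0^{1-\varepsilon}=\Ot(g^{-1/14})\,\Gamma N^{1-\varepsilon}.
\]
This is at most $\frac12\Gamma N^{1-\varepsilon}$, and so is the remaining depth.
\end{proof}

\section{Regions and Preprocessing}\label{sec:prep}

\begin{theorem}\label{thm:prep}
With high probability, $G$ can be prepared in $Nn^{o(1)}$ work and $g^{O(1)}N^{1-\varepsilon}$ depth.
\end{theorem}

Assume $N>g^{200}$. We build the region system in three stages, adding pivots as we go. The term ``clean'' always refers to the final pivot set. Parts of a partition may be disconnected. We take their connected components as the regions, which keeps every cover valid and does not increase its size.

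\subsection{Cells}

\begin{lemma}\label{lem:cells}
In $g^{O(1)}N$ work and $g^{O(1)}N^{0.6}$ depth, we can choose $\Ot(K)$ pivots and $O(\log n)$ partitions of $V$ into \emph{cells} of at most $N/K$ vertices, such that the following holds with high probability. Every clean walk, and every shortest path, has a cover by cells with $\Ot(K)$ segments in which each cell is used $\Ot(1)$ times.
\end{lemma}

\begin{proof}
Each partition is the set of leaves of a hierarchy with root $V$. A set $X$ with $|X|>N/K$ is split as follows, always using distances in $G$.

Let $r(z)$ be the least radius of a ball around $z$ that contains at least half of $X$, and let $r_0=\min_{z\in V}r(z)$. At least half of the $z\in X$ have $r(z)\le2r_0$. We can estimate $r(z)$ within a factor $2$. To do so, find by binary search the least weight $b$ such that edges of weight at most $b$ connect $z$ to half of $X$. Then $b\le r(z)\le Nb$, and rounding at scale $Nb$ gives the estimate. Trying $O(\log n)$ random $z\in X$ yields a vertex $o$ and a number $r$ with $r(o)\le r\le4r_0$. Make $o$ a pivot.

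Round at scale $r$ and draw $\rho\in[r,2r]$ at random. The vertices of $X$ at rounded distance more than $\rho$ from $o$ form one child. The others, called \emph{inner}, lie within $3r$ of $o$. Group them into children by their winners in a race at scale $r$ in which all of $V$ are centers. Each group lies in a ball of radius less than $r/4\le r_0$. So every child has at most $|X|/2$ vertices, the hierarchy has height $O(\log K)$, and it has $O(K\log K)$ internal nodes.

Put $\mu=r/(2\log^2n)$. Call $v$ \emph{safe at} $X$ if its rounded distance from $o$ differs from $\rho$ by more than $\mu$, and the lead at $v$ exceeds $2\mu$. Then all vertices of $X$ within distance $\mu$ of $v$ are in the same child as $v$. By Lemma~\ref{lem:race}, with probability $1-o(1)$, $v$ is safe at all the internal nodes containing it. With $O(\log n)$ independent hierarchies, every vertex has this property in some hierarchy.

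To cover a walk, take such a hierarchy for the current vertex $v$, and follow the walk until the first vertex $v'$ outside the leaf of $v$. Charge the segment to the lowest node $X$ containing both $v$ and $v'$, and continue from $v'$. The stretch from $v$ to $v'$ has length more than $\mu$, and one of its ends is inner. Between its first and last visits to the ball of radius $3r$ around $o$, a clean walk or a shortest path has length at most $6r$. Hence $X$ is charged $O(\log^2n)$ times. Summing over all nodes bounds the number of segments. Summing over the ancestors of a cell bounds its uses.
\end{proof}

We call the segments of this cover the \emph{legs} of the walk. A cell is \emph{large} if it has more than $N/(Kg)$ vertices. There are $\Ot(Kg)$ large cells, and we number them arbitrarily.

We now prepare the components of all cells recursively, in parallel. This lets us compute exact distances in $G$. A \emph{search} computes $\min_u(y(u)+d(u,v))$ for all $v$, given any labels $y$. To perform it, repeat the following $\Ot(K)$ times: relax all edges, and run Algorithm~1 on all components of cells. This is correct by Lemma~\ref{lem:cells}. It costs $Nn^{o(1)}$ work and $g^{O(1)}N^{1-\varepsilon}$ depth. The rest of the construction uses $g^{O(1)}$ searches.

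\subsection{Tracks}

\begin{definition}[Track]
A \emph{track} $P$ has \emph{hubs} $h_0,\dots,h_{g^4}\in V$ and a \emph{slack} $\beta$ with
\[
\textstyle\sum_s d(h_{s-1},h_s)\le d(h_0,h_{g^4})+\beta .
\]
It is \emph{attached} to some large cells, each in one \emph{slot} $s\in\{1,\dots,g^4\}$, with at most $g^{21}$ cells per slot. If $C$ is attached in slot $s$, the \emph{offset} of $u\in C$ is
\[
e_P(u)=\beta+d(h_{s-1},u)+d(u,h_s)-d(h_{s-1},h_s),
\]
and the four \emph{potentials of $P$ at $C$} are $\pm d(h_{s-1},\cdot)$ and $\pm d(h_s,\cdot)$.
\end{definition}

All hubs become pivots. A vertex lying in several cells is treated separately in each. For $u\in C$, let $c(u)$ be its least offset over the tracks attached to $C$, or $\infty$ if there are none.

Let $\sigma$ be a leg from $x$ to $y$ in a large cell $C$, and put $\eta=g^{-17}$. Define
\[
\lambda_\sigma(u)=d(x,u)+d(u,y)-w(\sigma),\qquad m_P(\sigma)=\min_{v\in\sigma}e_P(v).
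\]
The leg is \emph{crowded} if more than $|C|/g$ vertices $u\in C$ have $\lambda_\sigma(u)\le c(u)/100$. It is \emph{controlled} if, for every track $P$ attached to $C$, we have $m_P(\sigma)>0$ and some potential $\varphi$ of $P$ at $C$ has $\ex_\varphi(\sigma)\le\eta\,m_P(\sigma)$.

\begin{lemma}\label{lem:tracks}
With $g^{O(1)}$ searches we can choose $g^{O(1)}$ further pivots and $\Ot(K/g^{22})$ tracks, at most $M=\Ot(g^2)$ of them attached to each cell, such that with high probability every clean walk has $\Ot(K/g)$ crowded legs.
\end{lemma}

\begin{proof}
Choose $O(g\log n)$ random vertices from each large cell. Call the resulting set $S_0$ and add it to the pivots. With high probability, for all $x,y\in V$ and every large $C$, the set $S_0$ meets the $\lceil|C|/(2g)\rceil$ vertices of $C$ with least $d(x,\cdot)+d(\cdot,y)$, ties being broken by name.

List $0$ and all numbers $2^i\ex_a(e)$, where $a\in S_0$, $e$ is a directed edge, and $0\le i\le2\log N+1$. A sum $\xi$ of at most $N$ values of $\delta_a$ is a sum of at most $N^2$ edge excesses, so some list entry lies in $[\xi,2\xi]$. Sort and pad the list to $\Lambda[0]\le\dots\le\Lambda[2^B-1]$, where $B=O(\log n)$ and only the last entry is $\infty$.

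\smallskip\noindent\emph{Phases.} All vertices binary search for their offsets simultaneously. Each $u$ has an index $\mathrm{lo}(u)$, initially $0$. In phase $i=B-1,\dots,0$, its \emph{target} is $t(u)=\Lambda[\mathrm{lo}(u)+2^i-1]$. It is \emph{satisfied} once a track attached to its cell in this phase has $e_P(u)\le4t(u)$. At the end of the phase, each unsatisfied vertex adds $2^i$ to its index.

After the last phase, $c(u)\le4\Lambda[\mathrm{lo}(u)]$. If $\mathrm{lo}(u)>0$, the last phase that left $u$ unsatisfied had target $\Lambda[\mathrm{lo}(u)-1]$. Hence:
\begin{equation}\label{eq:phase}
\text{if $\nu$ is a list entry with $4\nu<c(u)$, some phase left $u$ unsatisfied with $t(u)\ge\nu$.}
\end{equation}

\smallskip\noindent\emph{Trials.} A \emph{chain} consists of $a\in S_0$, a list entry $\beta$, distinct large cells $C_1,C_2,\dots$, and vertices $x_i,y_i\in V$. We require that $\delta_a$, summed over consecutive terms of $x_1,y_1,x_2,y_2,\dots$, is at most $\beta$. Deleting cells leaves a chain. The chain \emph{catches} $u\in C_i$ if $u$ is unsatisfied and
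\[
t(u)\ge\max\{\beta,\ \delta_a(x_i,u),\ \delta_a(u,y_i)\}.
\]

A phase is a sequence of trials. A trial draws $60$ independent uniform samples from each large cell. It then looks for a chain of $\ell=g^{25}$ cells, with increasing or decreasing numbers, that catches all the samples in its cells. The phase ends with the first trial that finds none.

A trial takes $g^{O(1)}$ searches. It suffices to try for $\beta$ the targets of the samples. Fix $a$, $\beta$ and the direction. After searching from the samples, we know for each cell whether it is usable and which vertices may serve as $x_i$ and as $y_i$. For each $i$, $C$ and $v$, we compute the least sum for a sequence of $i$ cells that ends with $C$ and is then extended to $v$. To do this, take the minimum of the tables for $i-1$ over earlier cells, starting from the zero table. Restrict it to the permitted $x_i$ and propagate it under $\delta_a$. Then restrict to the permitted $y_i$ and propagate again. Each propagation is a search with labels shifted by $d(a,\cdot)$. The chain is recovered by tracing back.

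Given such a chain, form a track with slack $\beta$ and hubs $h_0=x_1$ and $h_s=y_{sg^{21}}$. Its slots are the consecutive groups of $g^{21}$ cells. A caught vertex $u$ in slot $s$ has $\delta_a(h_{s-1},u)+\delta_a(u,h_s)\le\beta+2t(u)$, so $e_P(u)\le4t(u)$. Attach the track only to those of its $\ell$ cells in which it satisfies at least $|C|/g^2$ previously unsatisfied vertices. Thus a cell receives at most $M=g^2B$ tracks in all.

\smallskip\noindent\emph{A successful trial attaches its track to at least $\ell/2$ cells.} Fix the hubs and the slack before drawing the samples. Call a cell \emph{misleading} if, for some slot, attaching it there would newly satisfy all its samples but fewer than $|C|/g^2$ vertices. This has probability at most $g^4g^{-120}$, independently for each cell. The expected number of misleading cells is $\Ot(Kg\cdot g^{-116})\le1$. So there are at least $\ell/2$ of them with probability at most $1/(\ell/2)!$. A union bound over the $N^{g^4+1}2^B$ choices of hubs and slack proves the claim. It follows that there are $\Ot(Kg\cdot M/\ell)=\Ot(K/g^{22})$ tracks, and $g^{O(1)}$ trials.

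\smallskip\noindent\emph{At the end of a phase, no chain catches at least $|C|/(2gB)$ vertices in each of $K/g^2$ cells.} Suppose that such a chain exists before a trial, and fix one. With high probability it catches all samples in at least $\frac12Kg^{-2}(2gB)^{-60}>\ell^2$ cells. By the Erd\H{o}s--Szekeres theorem, $\ell$ of these have monotone numbers. So that trial succeeds and is not the last.

\smallskip\noindent\emph{Crowded legs.} Suppose a clean walk $W$ has crowded legs in $K/g$ distinct cells, and keep one leg per cell. For each such leg $\sigma$, the choice of $S_0$ gives a pivot $a_\sigma$ and at least $|C|/(2g)$ vertices $u\in C$ with
\begin{equation}\label{eq:voters}
0<\lambda_\sigma(a_\sigma)\le\lambda_\sigma(u)\le c(u)/100 .
\end{equation}
The first inequality holds because $\sigma$ is clean. Let $\sigma^*$ minimize $\lambda_\sigma(a_\sigma)$, with value $\lambda^*$ and pivot $a$. Reversing $W$ if necessary, at least half of the other kept legs come after $\sigma^*$.

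Let $\sigma^*$ run from $x^*$ to $y^*$, and let $W'$ be the rest of $W$, from $y^*$ to its end $z$. Cleanness gives $w(\sigma^*)+w(W')<d(x^*,a)+d(a,z)$. Since $d(x^*,a)=w(\sigma^*)+\lambda^*-d(a,y^*)$, this says that $\ex_a(W')<\lambda^*$. So the later legs and their endpoints form a chain with some list entry $\beta\le2\lambda^*$.

For a later leg $\sigma$ from $x$ to $y$ and a vertex $u$ as in~\eqref{eq:voters},
\[
\delta_a(x,u)+\delta_a(u,y)=\lambda_\sigma(u)+\ex_a(\sigma)\le2\lambda_\sigma(u).
\]
Hence some list entry $\nu\le4\lambda_\sigma(u)<c(u)/4$ is at least each of $\beta$, $\delta_a(x,u)$ and $\delta_a(u,y)$. By~\eqref{eq:phase}, the chain catches $u$ at the end of some phase. Each later leg therefore has a phase in which $|C|/(2gB)$ vertices of its cell are caught. At least $K/g^2$ legs share the same phase, contradicting the previous claim.

So crowded legs occur in fewer than $K/g$ cells, and each cell has $\Ot(1)$ legs.
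\end{proof}

\begin{lemma}\label{lem:control}
In a clean walk $W$, all but $\Ot(K/g)$ of the legs in large cells are controlled.
\end{lemma}

\begin{proof}
Fix a track $P$. For each slot $s$ whose cells are used by legs of $W$, let $m_s$ be the least value of $m_P$ over those legs. Let $s^*$ minimize $m_s$. We discard the $\Ot(g^{21})$ legs in slot $s^*$.

Take another slot $s$. Let $v$ and $v'$ attain $m_s$ and $m_{s^*}$. Reversing the track or the walk if necessary, assume that $s<s^*$ and that $v$ precedes $v'$. Write $h^-=h_{s-1}$ and $h=h_s$. The definitions of slack and offset give
\begin{align*}
d(h^-,v')+d(v',h_{s^*})&\ge d(h^-,h_{s^*})\ge\sum_{i=s}^{s^*}d(h_{i-1},h_i)-\beta\\
&\ge d(h^-,v)+d(v,h)+d(h,v')+d(v',h_{s^*})-2m_s .
\end{align*}
Therefore
\begin{equation}\label{eq:star}
d(h^-,v')-d(h^-,v)\ge d(v,h)+d(h,v')-2m_s .
\end{equation}
Split $W$ at $v$ and $v'$ into $W_1,W_2,W_3$, and let $x$ and $z$ be its ends. Cleanness with respect to the pivot $h$ gives
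\begin{gather*}
w(W_2)<d(v,h)+d(h,v'),\\
w(W_1)+w(W_2)<d(x,h)+d(h,v'),\qquad w(W_2)+w(W_3)<d(v,h)+d(h,z).
\end{gather*}
By the first inequality and~\eqref{eq:star}, $W_2$ has excess less than $2m_s$ under $d(h^-,\cdot)$. Also,~\eqref{eq:star} implies $w(W_2)\ge d(v,h)+d(h,v')-2m_s$. Substituting this into the other two inequalities shows that $W_1$ has excess less than $2m_s$ under $-d(h,\cdot)$, and that $W_3$ has excess less than $2m_s$ under $d(h,\cdot)$.

In particular $m_s>0$. All but $2+6/\eta$ legs lie within one $W_i$ and have excess at most $\eta m_s$ under its potential. So $P$ violates the definition for $\Ot(g^{21}+g^4/\eta)=\Ot(g^{21})$ legs. There are $\Ot(K/g^{22})$ tracks.
\end{proof}

\subsection{Splitting the Cells}

A leg is \emph{good} if it lies in a large cell, is controlled, and is not crowded. A cell without tracks has no good legs, since there $c=\infty$.

\begin{lemma}\label{lem:split}
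Let $C$ be a large cell with at least one track. With $g^{O(1)}$ searches and calls to Lemma~\ref{lem:int}, we can construct $\Ot(1)$ partitions of $C$ such that, with high probability, every good leg in $C$ has a cover by their parts with $\Ot(g^{15})$ segments and size $\Ot(|C|/g)$.
\end{lemma}

Put $Q=g^5$, $\Delta=g^{-8}$ and $k=g^8$. We make $O(\log n)$ independent repetitions of the following construction.

\paragraph{Classes.} Let $c_1,\dots,c_Q$ be the values of $c$ on $C$ at ranks $\lceil i|C|/Q\rceil$. Draw $\alpha\in(1,2)$. The \emph{thresholds} are $0$, $\infty$, and all numbers $\alpha c_i/2$ and $\alpha c_i$. A \emph{band} is an interval $(t,t']$ between consecutive thresholds. A band with $t'>2t$ contains no $c_i$, so it contains $c(u)$ for at most $|C|/Q$ vertices.

The \emph{class} of $u$ is given by the band containing $c(u)$ and the first track whose offset at $u$ is in that band. Membership in a class depends only on how the offsets compare with $t$ and $t'$. The classes form one partition. Here and below, vertices not assigned to a part become singletons.

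\paragraph{Blocks.} Consider a class with $t>0$ and one of the four potentials $\varphi$ of its track. Put $\delta=\delta_\varphi$ and $\tau=\Delta t/20$. Draw a set $Z$ of $k$ uniform samples from $C$, and radii $\rho_1\in[2\tau,3\tau]$ and $\rho_2\in[3\tau,4\tau]$. The \emph{signature} of $v$ records, for each $z\in Z$, whether $\delta(v,z)\le\rho_1$ and whether $\delta(z,v)\le\rho_2$. Vertices of the class with equal signatures form a \emph{block}.

If $u$ and $v$ are in one block, then $Z$ misses both of the sets
\begin{equation}\label{eq:net}
\{z\in C:\delta(v,z)\le2\tau,\ \delta(u,z)>3\tau\},\qquad
\{z\in C:\delta(z,u)\le3\tau,\ \delta(z,v)>4\tau\}.
\end{equation}
By a union bound over $u$ and $v$, with high probability every such set that $Z$ misses has at most $\kappa|C|$ elements, where $\kappa=O(\log n/k)$.

\paragraph{Parts.} Work in the subgraph induced by a block, with lengths $\ex_\varphi$ rounded at scale $\tau$. Let $\mathcal B(v)$ be the set of vertices at rounded distance at most $\tau$ from $v$. For each \emph{rate} $q=1,\dots,\lceil\log N\rceil+1$, mark each vertex with probability $2^{-q}$. The centers are the vertices $x$ for which $\mathcal B(x)$ has no mark; they are found by one call to Lemma~\ref{lem:int} in the reversed graph. With high probability, every center has $|\mathcal B(x)|=O(2^q\log n)$.

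Run a race at scale $\tau$. The vertices that $x$ wins with value at most $\tau/2$ form a part, which is contained in $\mathcal B(x)$. Taking all classes together, each repetition gives one partition of $C$ for each of the four choices of potential and each rate.

\paragraph{Safety.} A vertex $v$ is \emph{safe} in a repetition if all of the following hold. The last two apply to each of the four potentials, when the class of $v$ has $t>0$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $|e_P(v)-t|>\Delta t$ for every track $P$ and every positive finite threshold $t$.
\item Each value tested in the signature of $v$ is more than $\tau/(100k)$ away from its radius.
\item At rate $q(v)=\lceil\log(2|\mathcal B(v)|)\rceil$, the vertex $v$ is a center and the lead at $v$ exceeds $\tau/\log^2n$.
\end{enumerate}
Condition (i) fails with probability $O(MQ\Delta)=o(1)$. For each potential, (ii) fails with probability at most $0.05$, and given the blocks, (iii) holds with probability at least $\frac12-o(1)$. The choices for different potentials are independent. So $v$ is safe with constant probability, and with high probability every vertex is safe in some repetition.

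\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $\sigma$ be good, and write $m_P=m_P(\sigma)>0$. For each track, fix a potential that controls $\sigma$. A class that meets $\sigma$, with band $(t,t']$ and track $P$, has $m_P\le t'$. Call it \emph{exceptional} if $m_P>2t$, and \emph{ordinary} otherwise.

We cover $\sigma$ greedily. At the current vertex $v$, called a \emph{start}, choose a repetition in which $v$ is safe. If the class of $v$ is exceptional, use the class itself. Otherwise use the part containing $v$, for the controlling potential of the class's track and the rate $q(v)$. This part has $\Ot(|\mathcal B(v)|)$ vertices. Follow $\sigma$ until it leaves the chosen set. It suffices to bound the segments that use one fixed repetition.

\smallskip\noindent\emph{Runs.} A \emph{run} is a maximal subwalk of $\sigma$ that lies in one class and contains a start. The offset $e_P$ is a constant plus the distances to two hubs. If the controlling potential is $+d(h,\cdot)$, the distance to $h$ grows along $\sigma$ by the length travelled, less at most $\eta m_P$. The other distance falls by at most the length travelled. So $e_P$ is nondecreasing along $\sigma$ up to an additive error $\eta m_P$. For $-d(h,\cdot)$ it is likewise nonincreasing.

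A run ends before $\sigma$ does only when some $e_P$ has crossed an endpoint $t$ of the band since the run's first start. Then $m_P\le t$, so the error is less than $\Delta t$. By (i), the crossing is in the direction of monotonicity, and no later safe vertex is on the original side. Thus each pair $(P,t)$ ends at most one run. There are $O(MQ)=\Ot(g^7)$ runs, and $O(M)$ in any one class.

\smallskip\noindent\emph{Exceptional classes.} The band of an exceptional class contains $m_P$ and has $t'>2t$. So there is at most one such class per track, and it has at most $|C|/Q$ vertices. Each of its runs needs one segment. The total size is $O(M^2|C|/Q)=\Ot(|C|/g)$.

\smallskip\noindent\emph{Segments in an ordinary run.} Here the excess of $\sigma$ under the controlling potential is
\[
\xi\le2\eta t=40g^{-9}\tau<\tau/(100k).
\]
Along $\sigma$, up to an error $\xi$, each $\delta(\cdot,z)$ is nondecreasing and each $\delta(z,\cdot)$ is nonincreasing. By (ii), each signature bit changes at most once from start to start. So the starts of the run lie in at most $2k+1$ blocks. For the same reason, the run stays inside a block between any two starts in that block.

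Let $v$ and $v''$ be successive starts in the run with the same block and rate. Let $x$ win $v$ with value $f$. Since $v$ is a center, $f\in[-\tau/8,0]$. The value of $x$ is at most $f+\xi\le\tau/2$ all the way to $v''$. So the segment from $v$ ended at a vertex won by some $x'\ne x$. Both $x$ and $x'$ have value at most $f+\xi$ at $v''$. By (iii), the winning value at $v''$ is then at most $f+\xi-\tau/\log^2n$, which is less than $f-\tau/(2\log^2n)$. Hence each block has $\Ot(1)$ starts, and the run has $\Ot(k)$ segments. Over all runs this gives $\Ot(g^{15})$ segments.

\smallskip\noindent\emph{Size of an ordinary run.} In each block choose a start with the largest $\mathcal B$. Call these starts $v_1,v_2,\dots$ in their order along $\sigma$. The sets $\mathcal B(v_i)$ are disjoint, and the run contributes size $\Ot(\sum_i|\mathcal B(v_i)|)$. Let $\bar x$ be the first start of the run and $\bar y$ its last vertex. Every $u\in\mathcal B(v_i)$ has $\delta(\bar x,u)\le2\tau$. Call $u$ a \emph{bridge} if $\delta(u,\bar y)\le5\tau$.

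Take non-bridges $u\in\mathcal B(v_i)$ and $u'\in\mathcal B(v_j)$ with $i\le j$. Then $\delta(v_i,u')\le2\tau$ and $\delta(u,v_j)\ge\delta(u,\bar y)-\xi>4\tau$. If $\delta(u,u')>3\tau$, then $u'$ lies in the first set of~\eqref{eq:net} for the pair $u,v_i$. Otherwise $u$ lies in the second set for the pair $u',v_j$. If there are $b$ non-bridges, there are at least $b^2/2$ such ordered pairs. Therefore $b^2/2\le2b\kappa|C|$, and $b\le4\kappa|C|$. Over all runs, non-bridges contribute $\Ot(g^7\kappa|C|)=\Ot(|C|/g)$.

\smallskip\noindent\emph{Bridges.} A bridge satisfies $d(\bar x,u)+d(u,\bar y)\le7\tau+\varphi(\bar y)-\varphi(\bar x)$. Hence $\lambda_\sigma(u)\le7\tau\le c(u)/100$, as $c(u)>t$. Since $\sigma$ is not crowded, at most $|C|/g$ vertices are bridges.

It remains to show that no $u$ is a bridge for two runs. Such runs would be in the same class. Let $\bar y$ end the earlier one, and let $\bar x$ be the first start of the later one. Follow $\sigma$ from $\bar y$ to $\bar x$, then shortest paths to $u$ and back to $\bar y$. This closed walk has excess at most $\xi+2\tau+5\tau\le8\tau$, and the excess of a closed walk is its length. So on the part of $\sigma$ between $\bar y$ and $\bar x$, every offset differs from its value at $\bar x$ by at most $16\tau<\Delta t$. By (i), all of that part lies in the class of $\bar x$. The two runs thus coincide.
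\end{proof}

\subsection{Putting the Stages Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:prep}]
Take the partitions into cells, together with their refinements from Lemma~\ref{lem:split}, refining all cells of one partition side by side. This gives $\Ot(1)$ partitions. Search from every pivot.

Cover a clean walk leg by leg. A leg that is not good uses its own cell. Legs in cells that are not large contribute size $\Ot(K)\cdot N/(Kg)$. By Lemmas~\ref{lem:tracks} and~\ref{lem:control}, the other legs that are not good contribute $\Ot(K/g)\cdot N/K$. Good legs contribute $\Ot(|C|/g)$ each; every cell is used $\Ot(1)$ times, and the cells have total size $\Ot(N)$. So the size is $\Ot(N/g)$, and there are $\Ot(Kg^{15})=\Ot(g^{129})$ segments. This verifies Definition~\ref{def:system}.

Finally, prepare the remaining regions recursively, in parallel. One level makes two successive batches of recursive calls, on graphs of at most $N/K$ vertices and total size $\Ot(N)$. Its other operations take $Nn^{o(1)}$ work and $g^{O(1)}N^{1-\varepsilon}$ depth. There are at most $\sqrt{\log n}$ levels, so the bounds follow. Each of the $n^{O(1)}$ random events we rely on fails with an arbitrarily small inverse polynomial probability.
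\end{proof}

From here on, $n$ and $m$ refer to the input graph again.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Prepare the graph, and run Algorithm~1 with $A=V$, label $0$ at the source, and label $\infty$ elsewhere. This takes $m^{1+o(1)}$ work and $m^{1-\varepsilon+o(1)}$ depth. If $m\le n^{1+1/220}$, the depth is $O(n^{0.998})$.

For larger $m$ we can instead use the algorithm of Shi and Spencer~\cite{SS}, which takes $\Ot(m+n\rho^2)$ work and $\Ot(n/\rho)$ depth on undirected real-weighted graphs. With $\rho=n^{1/440}$, this is $\Ot(m)$ work and $O(n^{0.998})$ depth.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dag}]
Let $v_1,\dots,v_n$ be the order, and put $\Omega=3\sum_e|w(e)|$. If $\Omega=0$, use Lemma~\ref{lem:int}. Otherwise, replace each edge $(v_i,v_j)$ by an undirected edge of weight $w(v_i,v_j)+(j-i)\Omega>0$, and solve \sssp{} in the component of the source.

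A simple path from $v_i$ to $v_j$ that uses only forward edges has new length $(j-i)\Omega$ plus its old length. This is at most $(j-i)\Omega+\Omega/3$. A simple path with a backward edge has new length at least $(j-i)\Omega+5\Omega/3$. So the new distances determine reachability and the old distances.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hopset}]
For each graph in the recursion, join every pivot to every vertex by an edge whose weight is their distance in that graph. This adds $m^{1+o(1)}$ edges and shortens no distance.

We claim that a shortest path in an $N$-vertex graph of the recursion can be replaced by an equally long path with at most $g^{200}N^{1-\varepsilon}$ edges. The base case is immediate. A shortest path that is not clean is replaced by two edges through a pivot. A clean one has a cover whose segments are shortest paths in their regions. By induction and concavity, it needs at most
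\[
\sum_R\bigl(1+g^{200}|R|^{1-\varepsilon}\bigr)\le g^{200}\,\Ot\bigl(g^{129\varepsilon}(N/g)^{1-\varepsilon}\bigr)\le g^{200}N^{1-\varepsilon}
\]
edges. Finally, identify the copies of each input vertex.
\end{proof}

\section{Prior and Related Work}

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
\textbf{Algorithm} & \textbf{Work} & \textbf{Depth} & \textbf{Setting}\\
\midrule
Radius-Stepping~\cite{BGST} & $\Ot(m+n\rho^2)$ & $\Ot(\rho+\frac n\rho\log L)$ & real, undirected\\
Scaling~\cite{CF,RHMGZ} & $\Ot(m\log L)$ & $n^{1/2+o(1)}\log L$ & integer, directed\\
\midrule
Parallel Dijkstra~\cite{PK} & $\Ot(m)$ & $\Ot(n)$ & real, directed\\
Shi and Spencer~\cite{SS} & $\Ot(m+n\rho^2)$ & $\Ot(n/\rho)$ & real, undirected\\
Karczmarz et al.~\cite{KNS} & $\Ot(m+n^{9/5}\rho^{17/5})$ & $\Ot(n/\rho)$, $\rho\le n^{1/17}$ & real, directed\\
Hair et al.~\cite{HLLZ} & $m^{1+o(1)}+n^{1+o(1)}\rho^2$ & $\Ot(n/\rho)$ & real, directed\\
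\emph{This work} & $m^{1+o(1)}$ & $O(n^{0.998})$ & real, undirected or acyclic\\
\bottomrule
\end{tabular}
\caption{Bounds for exact \sssp, including preprocessing. Those in the lower group do not depend on the weights.}\label{tab}
\end{table}

Table~\ref{tab} lists the closest results. The algorithms of~\cite{SS,KNS,HLLZ}, like Spencer's~\cite{Spencer} and Radius-Stepping, store lists of about $\rho$ nearby vertices. They achieve almost-linear work and polynomially sublinear depth when the average degree is polynomially large. For integer weights, depth below $\sqrt n$ is known on non-sparse graphs~\cite{ABPS}. For exact hopsets of linear size, a hopbound of about $\sqrt n$ is optimal~\cite{BH}. Corollary~\ref{cor:hopset} has a larger hopbound; its point is the construction time.

Several of our ingredients have earlier sources. The bounds $\varphi^\pm$ are landmark bounds, as in~\cite{GH}. The schedule $s_t$ is the ruler sequence, which resembles the universal restart strategy of~\cite{LSZ}. Races are due to Miller, Peng and Xu~\cite{MPX}, and detecting small balls by sampling follows Cohen~\cite{Cohen}. Covers that work for all paths at once appear in~\cite{HJS}.

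Signatures and the pair counting in Lemma~\ref{lem:split} adapt the pivot arguments of Fineman~\cite{F18}, Jambulapati, Liu and Sidford~\cite{JLS}, and Cao, Fineman and Russell~\cite{CFR}. Limiting the number of vertices that lie nearly between two others is also the aim of Fineman's betweenness reduction~\cite{F24}. Kogan and Parter~\cite{KP} use a small family of paths to shortcut all others. The guarantee of Lemma~\ref{lem:tracks} is modelled on approximately stable committees~\cite{JMW}, with vertices as voters and tracks as candidates, although we construct the committee differently.

\section{Conclusion}

Exact shortest paths with arbitrary real weights can be computed in almost-linear work and polynomially sublinear depth, in undirected graphs and in acyclic digraphs. Three questions remain. The first is to handle general digraphs. The main obstacle to our approach is Lemma~\ref{lem:control}, which uses symmetry to treat a walk that runs against a track. The second is to reduce the work overhead from $n^{o(1)}$ to polylogarithmic. The third is to approach the depth $n^{1/2+o(1)}$ that is known for polynomially bounded integer weights.

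\end{document}
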